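\documentclass{siamltex}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{fullpage}

\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\HS{{\rm HS}}
\def\Sine{{\rm Sine}_1}
\renewcommand{\hat}{\widehat}

\begin{document}

\title{Random matrix statistics in a planar cavity with rough boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a bounded, connected planar domain whose Dirichlet eigenvalues have the local statistics of the Gaussian orthogonal ensemble, as the energy cutoff tends to infinity through a set of upper density one. The domain differs from a rectangle only in an arbitrarily small disc. It is built from waveguides with random boundaries. By straightening these boundaries we show that a guide of polynomial length acts on its modes as a Haar distributed unitary matrix. A tree of such guides has negligible area, yet it imposes random matrix statistics on the whole cavity.
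\end{abstract}

\section{Introduction}
We study the eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of the Dirichlet problem
\begin{equation}
-\Delta u=\lambda u\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega,
\end{equation}
in a bounded, connected open set $\Omega\subset\RR^2$. By Weyl's law their mean density is $|\Omega|/4\pi$. The spectrum seen from the energy $\lambda$, and its statistics below the cutoff $\Lambda$, are described by
\begin{equation}
\Xi_{\Omega,\lambda}=\sum_j\delta_{|\Omega|(\lambda_j-\lambda)/4\pi},\qquad
\langle\Phi\rangle_{\Omega,\Lambda}=\frac1\Lambda\int_0^\Lambda\Phi(\Xi_{\Omega,\lambda})\,d\lambda .
\end{equation}
Here $\Phi$ is a bounded function of point configurations, continuous in the vague topology. Random matrix theory predicts that
\begin{equation}
\label{eq:goal}
\langle\Phi\rangle_{\Omega,\Lambda}\longrightarrow\EE\,\Phi(\Sine)\qquad\mbox{for all such }\Phi,
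\end{equation}
where $\Sine$ is the bulk point process of the Gaussian orthogonal ensemble (GOE), with unit density. Bohigas, Giannoni and Schmit \cite{BGS} conjectured this behavior for chaotic billiards. To our knowledge, it has not been known whether there is any domain for which \eqref{eq:goal} holds, even along a sequence of cutoffs.

Our aim is to construct one. Theorem \ref{thm:main} gives a fixed domain for which \eqref{eq:goal} holds, and the distribution of the gaps between all the eigenvalues below $\Lambda$ tends to the GOE spacing law, as $\Lambda\to\infty$ in a set of upper density one. There are two limitations. We do not obtain the limit through all values of $\Lambda$. Moreover, the domain is specially built and has many holes, so the conjecture of \cite{BGS} for a given chaotic billiard remains open.

Billiards with rough walls were studied heuristically and numerically in \cite{FS}. The closest rigorous results concern sequences of random operators. GOE statistics were obtained for weakly disordered lattice operators on long boxes in \cite{VV,SV}, and recently for random regular graphs of fixed degree in \cite{HHW,OAI1}; see also \cite{BH}. For random hyperbolic surfaces of large genus, the GOE variance of smooth linear statistics is proved in \cite{Rud}. The situation for quantum graphs is reviewed in \cite{BG}. Finite parts of a spectrum can often be prescribed \cite{CdV}, but this does not give \eqref{eq:goal}. A piece of small area carries a small fraction of the Dirichlet eigenvalues, so we must rearrange the eigenvalues of the rest of the cavity.

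The plan is as follows. Section \ref{sect:ideal} collects facts about straight guides and open cavities. Section \ref{sect:rand} analyzes one guide with a random boundary. In section \ref{sect:funnel} we assemble such guides into a funnel attached to a polygon, and in section \ref{sect:rad} we study the radiation through it. The eigenvalue statistics are derived in section \ref{sect:stat}, and section \ref{sect:summary} is a summary. Three deterministic lemmas are proved in the appendices.

We start from the idea of Alonso, Borcea and Garnier \cite{ABG}. They straighten the random boundary of a waveguide and find that the modes are coupled through their normal derivatives at the wall. When the roughness is slow enough to suppress backscattering, the amplitudes diffuse to the uniform distribution on a sphere. We need this for the whole propagator, with errors and lengths polynomial in the number of modes. Our funnel uses such guides to reduce the number of open modes step by step, and we show that this hardly changes the power radiated by any fixed source in the polygon. The last guide is closed by a reflection matrix from Dyson's circular orthogonal ensemble (COE), which then dictates the spectrum. Recovering a spectrum from a scattering matrix is the approach of \cite{DS}. The gradual exchange of absorption for randomness, controlled by a flux identity, is used for random matrices and lattice operators in \cite{SW,OAI2}.

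\section{Ideal waveguides and open cavities}
\label{sect:ideal}
Until section \ref{sect:fixed} we use units in which the wavelength is of order one. We fix $K>1$ and take $\lambda\in I=[1,K]$. The large parameter $M$ is the typical width of the guides. The constants $c,C$ are independent of $M$. A statement holds for {\em most} $\lambda$ if it fails on a set of measure $o(1)$. A quantity is {\em negligible} if it is $O(M^{-d})$ for every $d$, and an event has {\em overwhelming} probability if its complement has negligible probability.

\subsection{Modes}
In the guide $0<y<w$ with axis $z$, a Dirichlet solution of $(\Delta+\lambda)u=0$ is the sum of an evanescent part and of
\begin{equation}
\label{eq:modes}
\sum_{j=1}^{n(w)}\beta_j^{-1/2}\big(a_je^{i\beta_jz}+b_je^{-i\beta_jz}\big)\phi_j(y),\qquad
\phi_j=\sqrt{\frac2w}\sin\frac{\pi jy}{w},\quad\beta_j=\sqrt{\lambda-(\pi j/w)^2},
\end{equation}
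where $n(w)=\lfloor w\sqrt\lambda/\pi\rfloor$. Its flux is $|a|^2-|b|^2$. We shall use $O(\log M)$ different widths, all at least $M$. For each of them we ask that
\begin{equation}
\label{eq:thr}
|\lambda-(\pi j/w)^2|\ge w^{-3/2}\quad\mbox{for all }j,
\end{equation}
which excludes a set of measure $O(w^{-1/2})$. Let $\kappa=M^{-4/5}$ and $\gamma=M^{-41}$. For the widths $w\le3M$ we also ask that
\begin{equation}
\label{eq:sep}
\mbox{the numbers }0,\ \pm\kappa\mbox{ and }\beta_j-\beta_l,\ j\ne l,\mbox{ are at mutual distances at least }\gamma .
\end{equation}

This holds for most $\lambda$. The distance from $0$ and $\pm\kappa$ is controlled because $\beta_j-\beta_l$ is monotone in $\lambda$, and both it and its derivative have modulus at least $cM^{-2}$. The difference of two of the numbers $\beta_j-\beta_l$ is $\pi/w$ times a nontrivial integer combination of at most four radicals $\sqrt{t-j^2}$, where $t=\lambda w^2/\pi^2$. The product of these combinations over all signs of the radicals is a nonzero integer polynomial in $t$ of degree at most $8$. Its modulus is at least $M^{-24}$ at distance $M^{-3}$ or more from its roots. Since each factor is $O(M)$, each factor is then at least $cM^{-39}$. There are $O(M^4)$ combinations, so we exclude a set of $\lambda$ of measure $O(1/M)$.

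\subsection{Scattering matrices}
An {\em open cavity} is a bounded open set with finitely many semi-infinite straight guides, the leads, attached to it. If a lead meets another part of the cavity, we regard it as lying on a separate sheet. We use the following standard facts \cite{Gol}. For $\lambda$ outside a countable set, and $F\in L^2$ of compact support, the Dirichlet problem $(-\Delta-\lambda)u=F$ has a unique solution that is bounded in the leads and has incoming amplitudes $a$. This solution and its outgoing amplitudes $b$ are
\begin{equation}
\label{eq:scatt}
u=GF+\Psi a,\qquad b=Sa+\tfrac i2\Psi^TF .
\end{equation}
Here $G=(-\Delta-\lambda-i0)^{-1}$, the columns $\psi_j$ of $\Psi$ are the scattering states, and $S$ is symmetric and unitary. Moreover,
\begin{equation}
\label{eq:ImG}
\Psi^T=S\Psi^*,\qquad\operatorname{Im}G=\tfrac14\Psi\Psi^*,
\end{equation}
and $\pi^{-1}\operatorname{Im}G$ is the density of the absolutely continuous part of the spectral measure $dE$.

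\begin{lemma}
\label{lem:spec}
The following holds for open cavities and for bounded open sets, with $C$ depending only on $K$. Let $\chi,\chi'$ be indicator functions of bounded sets.

{\rm(i)} We have $\tr\chi E([0,2K])\chi\le C\int\chi$. For every unit square $\square$, we have $\int_I\sum_j\|\psi_j\|^2_{H^1(\square)}d\lambda\le C$.

{\rm(ii)} If $\chi\,dE\,\chi'$ has total variation $v$ on $[0,2K]$ in the Hilbert--Schmidt norm, then $\|\chi G\chi'\|\le s+1$ for all $\lambda\in I$ outside a set of measure $Cv/s$.
\end{lemma}

\begin{proof}
The kernel of the Dirichlet resolvent $(1-\Delta)^{-1}$ is dominated by the planar one, which is square integrable. Thus $\|u\|_\infty\le C\|(1-\Delta)u\|_2\le C\|u\|_2$ on the range of $E([0,2K])$. This bounds the diagonal of the kernel of that projection and gives the trace estimate. The bound on the $\psi_j$ follows from \eqref{eq:ImG} and Caccioppoli's inequality. Part (ii) is the weak type $(1,1)$ inequality for the Cauchy transform of a measure with values in a Hilbert space \cite[Chapter II, \S5]{Stein}. The spectrum above $2K$ contributes at most $1$.
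\end{proof}

\subsection{Elimination of the evanescent modes}
\label{sect:glue}
Our domains have area at most $M^C$. They consist of pieces joined by straight guides, each at least as long as it is wide. We regard each piece as an open cavity. By Lemma \ref{lem:spec}, the cut-off resolvents of any polynomial number of pieces, or unions of pieces, have norms at most $M^C$ for most $\lambda$. Bounds of this kind are familiar, see \cite{LSW}.

For such $\lambda$, let $u$ be a solution of norm at most $M^C$ in a union of pieces. Then, {\em in each piece, $u$ satisfies \eqref{eq:scatt} up to an error $O(e^{-M^{1/5}})$.} Indeed, by \eqref{eq:thr}, the evanescent part of $u$ in a joining guide is $O(M^Ce^{-cw^{1/4}})$ at distance $w/2$ from the piece. Cut it off there, continue the propagating part along the lead, and apply \eqref{eq:scatt} with the small extra source created by the cutoff. We may therefore compose pieces through their propagating amplitudes, provided that the resulting linear equations have inverses of polynomial norm.

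\section{Waveguides with random boundaries}
\label{sect:rand}
Fix $w\in[M,3M]$. Let $h$ be the inverse Fourier transform of the indicator function of $\{\gamma/2\le|\omega|\le\kappa\}$, multiplied by an even smooth cutoff at scale $M/\gamma$, equal to one near zero. At distance $\gamma/2$ or more from the jumps, $\hat h$ differs negligibly from that indicator function. We take $\nu$ consecutive intervals of length $\ell=M^{43}$. In each of them, with $z$ measured from its left end, the guide is
\begin{equation}
0<y<w+\eps s\,h(z-\zeta).
\end{equation}
The sign $s=\pm1$ is uniform, and $\zeta/\ell$ has a fixed smooth density supported in $[1/3,2/3]$. All these variables are independent. Note that $\EE e^{i\omega\zeta}$ is negligible for $|\omega|\ge\gamma$. We set
\[
\nu=\lceil\eps^{-2}M^{C_1}\rceil,\qquad\eps=M^{-C_2},
\]
where $C_1$ and then $C_2$ are chosen large. In this section the exponents denoted by $C$ do not depend on $C_1$ or $C_2$.

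\subsection{Change of coordinates and mode coupling}
Consider one bump. Following \cite{ABG}, put $y=\xi g(z)$ with $g=1+\eps sh(z-\zeta)/w$. The quadratic form of the equation becomes
\[
\int\!\!\int_0^w\Big(\big|\partial_zu-\xi\tfrac{g'}{g}\partial_\xi u\big|^2+g^{-2}|\partial_\xi u|^2-\lambda|u|^2\Big)g\,d\xi\,dz .
\]
The coefficients are analytic in $\eps$. They differ from the unperturbed ones by $O(\eps M^C)$, on a range of length $O(M^C)$. By \eqref{eq:thr}, the outgoing Green's function of the straight guide, evanescent modes included, maps $H^{-1}$ to $H^1$ on this range with norm $O(M^C)$. Hence the Born series converges for $|\eps|\le M^{-C}$. The transfer matrix $T$, which maps $(a,b)$ from the left end of the interval to the right end, is analytic and bounded in such a disc.

In the original coordinates, the $\eps$-derivative of a scattering state $\psi$ solves the unperturbed equation with boundary value $-sh\,\partial_y\psi$ at $y=w$. By Green's formula, the first order coupling between forward modes is $s$ times
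\begin{equation}
\label{eq:X}
X_{jl}(\zeta)=\frac{i\,\phi_j'(w)\phi_l'(w)}{2\sqrt{\beta_j\beta_l}}\;\hat h(\beta_l-\beta_j)\,e^{i(\beta_l-\beta_j)\zeta}.
\end{equation}
The coupling between forward and backward modes contains $\hat h(\beta_j+\beta_l)$ instead. It is negligible, since $\beta_j+\beta_l>2\kappa$ by \eqref{eq:thr}.

The differences $\beta_{j-1}-\beta_j$ increase with $j$. Let $J$ be the largest $j\le n(w)$ for which $\beta_{j-1}-\beta_j<\kappa$, so that $J\asymp M$. By \eqref{eq:sep}, the entry \eqref{eq:X} is negligible unless $j\ne l$ and $j,l\le J$. We discard the other entries. Then $X\in\mathfrak{su}(J)$, and $|X_{j,j+1}|\ge cM^{-3}$ for $j<J$. Let $\mathbf X$ act as $X\oplus0$ on $a$, and as its conjugate on $b$. With $\mathcal B=\operatorname{diag}(\beta,-\beta)$ we obtain
\begin{equation}
\label{eq:T}
T=e^{i\mathcal B\ell}\big(e^{\eps s\mathbf X}+\eps^2Y(\zeta)\big)+O(\eps^3M^C),\qquad
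Y(\zeta)=e^{-i\mathcal B\zeta}Y(0)e^{i\mathcal B\zeta},\quad\|Y\|\le M^C .
\end{equation}

\subsection{Forward scattering}
Up to a negligible error, $\EE Y$ is the diagonal part $Y_0$ of $Y$, and $Y_0$ is purely imaginary by conservation of flux at order $\eps^2$. We drop its negligible real part. The matrix $\hat T=e^{i\mathcal B\ell}e^{\eps^2Y_0}e^{\eps s\mathbf X}$ is then unitary, and
\[
\hat T^{-1}T=1+\eps^2(Y-\EE Y)+O(\eps^3M^C).
\]
Index the bumps by $k$, and let $\Gamma_k=\hat T_k\cdots\hat T_1$ and $H_k=\Gamma_k^{-1}T_k\cdots T_1$. Then
\[
H_k-H_{k-1}=\Gamma_{k-1}^{-1}\big(\hat T_k^{-1}T_k-1\big)\Gamma_{k-1}H_{k-1}.
\]
Until $\|H_k\|$ exceeds $2$, this is a martingale increment of size $O(\eps^2M^C)$ plus a term $O(\eps^3M^C)$. Azuma's inequality, applied to each entry, gives with overwhelming probability
\begin{equation}
\label{eq:H}
\max_{k\le\nu}\|H_k-1\|\le M^C(\eps^2\sqrt\nu+\eps^3\nu)\le M^{-10},
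\end{equation}
if $C_2$ is large. The block of $\Gamma_\nu$ on the first $J$ forward modes is a deterministic phase times a matrix $V_\nu\in SU(J)$. On the other forward modes, $\Gamma_\nu$ is diagonal and deterministic.

\subsection{The long range limit}
Let $d=M^{25}$. Let $\varphi$ be a polynomial on $SU(J)$ of degree at most $d$ in the entries and their conjugates, with Haar mean zero. Differentiation along $V\mapsto e^{tX}V$ defines a skew-adjoint operator $X_*$ on these polynomials, with $L^2$ norm at most $d\|X\|$. Take $C_2$ so large that $\eps d\|X\|\le1$. The operator $\mathcal T\varphi(V)=\EE\varphi(e^{\eps sX}V)$ equals $\EE\cos(\eps|X_*|)$, so
\begin{equation}
\label{eq:gap}
0\le\langle\varphi,\mathcal T\varphi\rangle\le\|\varphi\|^2-\tfrac13\eps^2\,\EE\|X_*\varphi\|^2 .
\end{equation}

Take $\omega=\beta_j-\beta_{j+1}$ with $j<J$. By \eqref{eq:sep}, up to negligible errors, $\EE[X\cos\omega\zeta]$ and $\EE[X\sin\omega\zeta]$ are multiples, of size at least $cM^{-3}$, of the two off-diagonal generators of $SU(2)$ in the coordinates $j,j+1$. Every element of $SU(J)$ is a product of $O(J^2)$ exponentials of these generators with bounded coefficients, by Givens elimination and Euler angles. Therefore
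\[
2\|\varphi\|^2=\int\|\varphi(V\cdot)-\varphi\|^2dV\le M^C\,\EE\|X_*\varphi\|^2+o(1)\|\varphi\|^2 .
\]
With \eqref{eq:gap}, this shows that $\mathcal T$ contracts these polynomials by a factor $1-\eps^2M^{-C}$.

Now let $V_0$ be independent of the guide, with density proportional to $(1-\|V-1\|_\HS^2/4J)^d$. This is a polynomial of degree $d$. The ball of radius $d^{-1/2}$ has Haar measure at least $e^{-CM^2\log M}$, so the density is at most $e^{CM^2\log M}$. It follows that $\|V_0-1\|\le M^{-10}$ with overwhelming probability. The density of $V_\nu V_0$ is obtained from that of $V_0$ by applying $\nu$ times the operator $\mathcal T$ and a fixed translation. Its $L^2$ distance from $1$ is thus at most $\exp(CM^2\log M-M^{C_1-C})$, which is negligible for large $C_1$. Together with \eqref{eq:H}, this proves the result of this section.

\begin{proposition}
\label{prop:haar}
The random guide does not depend on $\lambda$, and its length is deterministic and polynomial in $M$. For each $\lambda$ satisfying \eqref{eq:thr} and \eqref{eq:sep}, it can be coupled with a Haar distributed $V\in SU(J)$ so that, with overwhelming probability, the partial products $T_k\cdots T_1$ and their inverses have norm at most $2$, and
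\[
T_\nu\cdots T_1=\operatorname{diag}\big(\hat V,\overline{\hat V}\big)+O(M^{-10}),\qquad\hat V=e^{i\alpha}V\oplus D .
\]
The phase $\alpha$ and the diagonal unitary matrix $D$ are deterministic.
\end{proposition}

\section{The funnel}
\label{sect:funnel}
Let $q=\lceil\log M\rceil$, and define $\delta$ by $(1+\delta)^q=2$. We also use an angle $\theta$, which tends to zero slowly as $M\to\infty$.

\subsection{Tapers and junctions}
A {\em taper} joins two guides with widths in $[M,3M]$ and has one straight wall. The next lemma is proved in appendix \ref{ap:taper}.

\begin{lemma}
\label{lem:taper}
For any two such widths there is a monotone taper of length $O(M^{20})$ with the following property, for $\lambda$ outside a set of measure $O(M^{-1/2})$. Up to an error $O(M^{-10})$, its scattering matrix transmits each mode of the narrow guide to the mode with the same index, and reflects each remaining mode of the wide guide into itself, with unimodular coefficients.
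\end{lemma}

We use three kinds of {\em junctions}.
\begin{enumerate}
\item A {\em bend} is a guide of constant width $M$ that turns by the angle $\pm\theta$. Its center line is smooth, with curvature of one sign and of size $O(\theta/M)$ on a length $M$.
\item In a {\em merge}, the common wall of two adjacent guides of width $M$ ends, and they become one guide of width $2M$.
\item In the {\em comb}, a guide of width $2M(1+2\delta)B$ is divided into $B$ parallel guides of width $2M$, by equally spaced walls of thickness $4M\delta$, with half a wall at each side.
\end{enumerate}
The following lemma is proved in appendix \ref{ap:junc}.

\begin{lemma}
\label{lem:junc}
Let $r$ be the $n\times n$ reflection matrix of a junction, from either side. Then $\|r\|_\HS^2=o(n)$ for most $\lambda$.
\end{lemma}

\subsection{Geometry}
\label{sect:geom}
A {\em cell} starts from a guide of width $w_0$. It consists of a taper to the width $w=(1+\delta)w_0$, a straight guide of length $L_0\in[M^4,2M^4]$, the random guide of section \ref{sect:rand}, and a second taper. The final width is $w_0$, or $w_0/(1+\delta)$ for a {\em narrowing} cell. Different cells are independent. Choose $p$ so that all cells are shorter than $M^p$, and let $B=2^m$ with $m=\lceil p\log_2M\rceil$. Define
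\[
W=\theta^2,\qquad R=2M(1+2\delta)B/W .
\]
We take $W\ge1/\log M$, so $R$ is polynomially bounded in $M$.

We call a connected open set {\em rectilinear} if it is the interior of a finite union of closed rectangles with sides parallel to the axes. Let $P$ be such a set, equal to $\{z<0\}$ near the origin. To the dilated set $RP$ we attach the corridor $[0,2WR)\times(0,WR)$, then the comb, and then $m$ stages. A stage starts with parallel guides of width $2M$, repeated with some period $\Pi\ge2M$. It consists of the following $q+3$ {\em layers}.
\begin{enumerate}
\item In each of the first $q$ layers, every guide passes through a narrowing cell. The width is then $M$.
\item Every guide passes through a cell and bends upward by $\theta$.
\item Every guide passes through a cell and bends back. We group the guides in neighboring pairs, and delay this layer in the lower guide of each pair by the horizontal distance $(\Pi-M)/\tan\theta$. The two guides then run side by side.
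\item Both guides of a pair pass through a cell, bulging away from each other, and then merge.
\end{enumerate}
For small $\theta$ and $\delta$ the guides do not overlap. Each stage halves their number and doubles $\Pi$, so a single guide remains. We close it by the {\em termination}: a cell, a straight guide whose length $L$ is independent and uniform in $[M^2,2M^2]$, and a transverse wall.

Call the resulting random domain $\Omega_M$. The funnel $\Omega_M\setminus RP$ has $O(\log^2M)$ layers, and its diameter is $O(WR/\theta+M^p\log^2M)=o(R)$.

\subsection{Reflection from a block}
A layer is a union of independent {\em blocks}. A block consists of one cell, or two in the case of a merge, together with the junction that follows, if any. Composing its pieces gives a reflection matrix $U$ and a transmission matrix $t$ for waves coming from the polygon, with $U^*U+t^*t=1$. In the {\em model block} we replace the tapers and random guides by their approximations in Lemma \ref{lem:taper} and Proposition \ref{prop:haar}.

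In the wide part of a cell we have $\beta_j\ge c\sqrt\delta$ for $j\le n(w_0)$. Thus $\beta_{j-1}-\beta_j<\kappa$ for these $j$, and
\[
n(w_0)\le J\le n(w)=n(w_0)+o(M).
\]
In the model block, a mode $j>J$ therefore travels between the two tapers without coupling to anything. Its round trip phase is $2\beta_jL_0$ plus a deterministic number. For a uniformly chosen $L_0$, this phase lies within $M^{-2}$ of $2\pi\mathbb Z$ with probability $O(M^{-2})$. There are $O(M\log M)$ such phases for all types of cells. By Fubini's theorem we can fix $L_0$ so that, for most $\lambda$, none of them lies that close.

We call $\lambda$ {\em regular} if it has this property and satisfies \eqref{eq:thr}, \eqref{eq:sep} and the conclusions of Lemmas \ref{lem:taper} and \ref{lem:junc}. Most $\lambda$ are regular.

\begin{lemma}
\label{lem:block}
Fix a regular $\lambda$, a matrix $Z$ with $\|Z\|\le1$, and vectors $f,g$. With overwhelming probability, uniformly in these data, the equations for the amplitudes inside the block have an inverse of polynomial norm, $1-ZU$ is invertible, and
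\begin{equation}
\label{eq:block}
|\langle g,U(1-ZU)^{-1}f\rangle|\le M^{-1/3}|f|\,|g| .
\end{equation}
\end{lemma}

\begin{proof}
Start with the model block, and let $|f|=|g|=1$. We may absorb the transmission phases of the first taper in $Z,f,g$. Keep only the modes $j\le J$. Let $\hat r$ be the reflection matrix of everything beyond the random guide. It is the direct sum of the reflection matrix of the junction, up to phases, and of a unitary matrix of size $o(M)$. By Lemma \ref{lem:junc}, only $o(M)$ of its singular values exceed $1/10$.

After absorbing $e^{i\alpha}$ in $\hat r$, the reflection matrix just before the random guide is $\hat U=V^T\hat rV$. For a merge, $V$ is the direct sum of two independent Haar matrices. The first taper reflects the modes $n(w_0)<j\le J$ by a diagonal unitary matrix $D'$. With $\hat Z=Z\oplus D'$, the matrix $U(1-ZU)^{-1}$ of the model block is a submatrix of $\hat U(1-\hat Z\hat U)^{-1}$.

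We use concentration of measure \cite[Theorem 5.17]{Meckes}: a function on a product of copies of $SU(J)$ with Lipschitz constant $l$ in the Hilbert--Schmidt norm deviates from its mean by more than $x$ with probability at most $C\exp(-cJx^2/l^2)$. Also, a homogeneous polynomial in the entries of $V$ of degree between $1$ and $J-1$ has mean zero, by invariance under the center of $SU(J)$.

Apply these facts to the bilinear form of $V\hat ZV^T$, on nets in the unit spheres of the singular subspaces of $\hat r$ with singular values above $1/10$. The nets have $e^{o(M)}$ points. With overwhelming probability,
\begin{equation}
\label{eq:net}
\|(\hat Z\hat U)^2\|\le\|\hat rV\hat ZV^T\hat r\|\le\tfrac2{10}+\tfrac14<\tfrac12 .
\end{equation}
Thus the series $\sum_k\langle g,\hat U(\hat Z\hat U)^kf\rangle$ converges geometrically. Its terms with $k\le\log^2M$ have mean zero and Lipschitz constant $2(k+1)$, so each is at most $M^{-2/5}$ with overwhelming probability. The sum is then $o(M^{-1/3})$.

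Estimate \eqref{eq:net} also holds with $Z=0$. Together with the choice of $L_0$, it shows that the equations linking the tapers, random guides and junction of the model block have an inverse of norm $O(M^2)$. The same is then true for the actual block, and the two reflection matrices differ by $O(M^{-6})$. Since $(1-ZU)^{-1}$ is bounded for the model block, \eqref{eq:block} follows. The amplitudes inside a random guide are controlled by Proposition \ref{prop:haar}.
\end{proof}

\begin{lemma}
\label{lem:term}
For regular $\lambda$, the reflection matrix of the termination can be coupled with a COE matrix of size $n(2M)$ so that, with probability $1-o(1)$, they differ by $O(M^{-6})$ and the internal equations have an inverse of polynomial norm.
\end{lemma}

\begin{proof}
Now $\hat r$ is diagonal and unitary. Given $L$, the matrix $\hat U=V^T\hat rV$ is uniform among the symmetric unitary matrices with determinant $\det\hat r$. The phase of $\det\hat r$ is $2L\sum_j\beta_j$ plus a constant, so it is uniform up to $o(1)$ in total variation. Hence $\hat U$ is COE up to the same error. Eliminating the modes $j>n(2M)$ commutes with the action $\hat U\mapsto(v\oplus1)\hat U(v\oplus1)^T$ of unitary matrices $v$. The result is again COE, because this invariance characterizes the ensemble. The net argument gives $\|(0\oplus D')\hat U(0\oplus D')\|\le1/2$, and we pass from the model to the actual termination as before.
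\end{proof}

\section{Radiation through the funnel}
\label{sect:rad}
From now on $\lambda$ is uniform in $I$ and independent of the funnel. Let $\mathcal O_k$ be the open cavity made of $RP$, the corridor, the comb and the first $k$ layers, continued by leads. Let $\mathcal O_*$ be the last of these, which has one lead. We give the objects in \eqref{eq:scatt} the corresponding index. Let $\chi$ be the indicator function of the union $P'$ of $RP$ and the first half of the corridor, and put
\[
A_k=\chi\operatorname{Im}G_k\,\chi,\qquad\rho=R^2|P|/4\pi .
\]
For all these cavities,
\begin{equation}
\label{eq:weyl}
\tr\chi E(I)\chi=(1+o(1))\rho|I| .
\end{equation}
Indeed, as the distance from a point to the boundary tends to infinity, the diagonal of the heat kernel converges to the planar one, and hence so does the local spectral measure. The remaining points of $P'$ fill an area $o(R^2)$ and are handled by Lemma \ref{lem:spec}(i).

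\subsection{The polygon with a wide opening}
We first show that waves sent in through the corridor fill the polygon. The proof uses the billiard flow and is in appendix \ref{ap:poly}.

\begin{lemma}
\label{lem:poly}
For fixed small $W>0$ and $\eta>0$, there is $\tau>0$ such that the following holds for large $R$ and all $\lambda\in I$. Let $u_1,\ldots,u_N$ solve $(\Delta+\lambda)u=0$ in $P'$ and vanish on its walls. Suppose that their vectors of amplitudes traveling in the corridor towards $RP$ are orthonormal, and that $N\ge(1-\tau)n(WR)$. Then $\sum_j\|\chi u_j\|^2\ge(1-\eta)R^2|P|$.
\end{lemma}

Consider the solution $\Psi_0v$. Let $a$ and $b$ be its amplitudes in the corridor, towards and away from $RP$. Conservation of flux gives $|a|=|b|$. By section \ref{sect:glue}, $a=tv+rb$ up to a negligible error, where $t$ and $r$ belong to the comb. By Lemma \ref{lem:junc}, for most $\lambda$ we can impose $o(MB)$ linear conditions on $v$ so that $|rb|=o(1)|b|$ and $|tv|=(1-o(1))|v|$. We also ask that $v$ be orthogonal to a top singular vector of $\chi\Psi_0$.

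On the resulting subspace, of dimension $(1-o(1))n(WR)$, we have $|a|\ge(1-o(1))|v|$. Choose an orthonormal basis of it whose images $a$ are orthogonal, and apply Lemma \ref{lem:poly}. Since $4A_0=\chi\Psi_0\Psi_0^*\chi$, we get
\[
\tr A_0-\|A_0\|\ge(1-o(1))\pi\rho\qquad\mbox{for most }\lambda .
\]
The comb does not depend on $W$. This conclusion, proved for each fixed $W$, therefore persists if $W=\theta^2\to0$ slowly enough. We choose $\theta$ in this way. On the other hand, $\int_I\tr A_0\,d\lambda\le(1+o(1))\pi\rho|I|$ by \eqref{eq:weyl}. Using $\|A_0\|_\HS^2\le\|A_0\|\tr A_0$, we conclude that
\begin{equation}
\label{eq:A0}
\tr A_0=(1+o(1))\pi\rho,\qquad\|A_0\|_\HS=o(\rho)\qquad\mbox{for most }\lambda .
\end{equation}

\subsection{Adding one layer}
The next lemma requires no knowledge of the cavity behind the layer.

\begin{lemma}
\label{lem:layer}
Let $U$ and $t$ be the block diagonal reflection and transmission matrices of a layer, at a regular $\lambda$. Fix a unitary matrix $S$ and a vector $f$. With overwhelming probability, $\|(1-SU)^{-1}\|\le M^C$ and
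\[
|t(1-SU)^{-1}f|^2=\big(1+O(M^{-1/4})\big)|f|^2 .
\]
\end{lemma}

\begin{proof}
Let $|f|=1$. We reveal the blocks $U_x$ one at a time. For a set $\mathcal I$ of revealed blocks, let $U_{\mathcal I}$ be $U$ with the other blocks replaced by zero, and put
\[
H=(1-SU_{\mathcal I})^{-1},\qquad u=Hf,\qquad g=S^*H^*f .
\]
Then $u-f=SU_{\mathcal I}u$ and $Sg-f=U_{\mathcal I}^*g$. Taking norms and using $\|U_x\|\le1$, we find that
\begin{equation}
\label{eq:ward}
\sum_{x\notin\mathcal I}|u_x|^2\le2\operatorname{Re}\langle f,Hf\rangle-1,\qquad
\sum_{x\notin\mathcal I}|g_x|^2\le2\operatorname{Re}\langle f,Hf\rangle-1 .
\end{equation}
For $x\notin\mathcal I$, the diagonal block $Z=(HS)_{xx}$ is a contraction. Indeed, if $v$ is supported in $x$, then $v'=HSv$ satisfies $v'=S(v+U_{\mathcal I}v')$, so that $|v'|^2\le|v|^2+\sum_{y\in\mathcal I}|v_y'|^2$. By the resolvent identity, revealing $x$ changes $\langle f,Hf\rangle$ by
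\[
\langle g_x,U_x(1-ZU_x)^{-1}u_x\rangle .
\]

Initially $\langle f,Hf\rangle=1$. Suppose that its modulus is still at most $2$ when $k$ blocks remain. By \eqref{eq:ward}, one of them has $|u_x||g_x|\le3/k$, and we reveal it next. This choice depends only on the revealed blocks, so Lemma \ref{lem:block} applies conditionally on them. With overwhelming probability the new inverse exists, and the change is at most $3M^{-1/3}/k$. Summing over $k\le B$ closes the induction and gives
\[
\langle f,(1-SU)^{-1}f\rangle=1+O(M^{-1/4}).
\]
By polarization and a union bound, all entries of $(1-SU)^{-1}$ are $O(1)$, which bounds its norm. Finally, for $u=(1-SU)^{-1}f$ we have $|tu|^2=|u|^2-|u-f|^2=2\operatorname{Re}\langle f,u\rangle-1$.
\end{proof}

\subsection{The cavity with one lead}
For a source $F$ supported in $P'$, let $f_k=\frac i2\Psi_k^TF$ be the outgoing amplitudes in $\mathcal O_k$. By \eqref{eq:ImG}, $|f_k|^2=\langle F,A_kF\rangle$. Apply section \ref{sect:glue} to $G_{k+1}F$, in $\mathcal O_k$ and in the pieces of the next layer. With probability $1-o(1)$, for all $k$ and $F$,
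\[
f_{k+1}=\mathcal M_kf_k+O\big(M^Ce^{-M^{1/5}}\big)\|F\|,\qquad\mathcal M_k=t(1-S_kU)^{-1}.
\]
There are $O(\log^2M)$ layers and $\|\mathcal M_k\|\le M^C$. Thus $f_*=\mathcal Mf_0$ up to a negligible multiple of $\|F\|$, where $\mathcal M$ is the product of the $\mathcal M_k$. Each layer is independent of the earlier ones. By Lemma \ref{lem:layer}, $\mathcal M$ preserves the norm of any fixed vector up to a factor $1+o(1)$, with overwhelming probability.

Write the singular value decomposition $f_0=\sum_j\sqrt{\alpha_j}\,\langle F_j,F\rangle v_j$, where the $\alpha_j$ are eigenvalues of $A_0$. It has polynomially many terms. By polarization, $\langle\mathcal Mv_j,\mathcal Mv_l\rangle=\delta_{jl}+o(1)$ for all $j,l$ simultaneously. Up to a negligible error of rank $O(M)$, the operator $A_*$ acts on the span of the $F_j$, with entries $\sqrt{\alpha_j\alpha_l}\,(\delta_{jl}+o(1))$. Hence
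\begin{equation}
\label{eq:compare}
|\tr(A_*-A_0)|+\|A_*-A_0\|_\HS\le o(1)(1+\tr A_0).
\end{equation}

\begin{proposition}
\label{prop:open}
In probability, $\tr A_*/\pi\rho\to1$, $\|A_*\|_\HS/\rho\to0$ and $\|\chi G_*\chi\|/\rho\to0$.
\end{proposition}

\begin{proof}
The first two limits follow from \eqref{eq:A0} and \eqref{eq:compare}. Thus, for funnels in a set of probability $1-o(1)$, they hold for most $\lambda$. On this set of $\lambda$, the absolutely continuous part of $\chi\,dE\,\chi$ has trace $(1-o(1))\rho|I|$ and Hilbert--Schmidt variation $o(\rho)$. By \eqref{eq:weyl}, all the rest of this positive measure on $I$, including its atoms, has trace $o(\rho)$. Its total variation on $I$ is therefore $o(\rho)$. The weak type inequality used in Lemma \ref{lem:spec}(ii) shows that the spectrum in $I$ contributes $o(\rho)$ to $\chi G_*\chi$ for most $\lambda$. The spectrum outside $I$ contributes at most $1/\operatorname{dist}(\lambda,\partial I)$.
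\end{proof}

\section{Eigenvalue statistics}
\label{sect:stat}
\subsection{Closing the last guide}
Let $G$ be the resolvent of $\Omega_M$ at $\lambda$, and let $\varphi_j$ be its normalized eigenfunctions. By Lemma \ref{lem:spec}(i) and the Cauchy--Schwarz inequality,
\[
\sum_{\lambda_j\le2K}\|(1-\chi)\varphi_j\|\le C|\Omega_M|^{1/2}|\Omega_M\setminus P'|^{1/2}=o(\rho).
\]
Lemma \ref{lem:spec}(ii) then gives $\|G-\chi G\chi\|=o(\rho)$ in probability.

Write $\Psi=\chi\Psi_*$, $S=S_*$ and $n=n(2M)$. Let $U$ be the COE matrix of Lemma \ref{lem:term}. Given $\lambda$, it is independent of $\mathcal O_*$. With a symmetric unitary square root of $S$, the matrix $S^{1/2}US^{1/2}$ is again COE. We recall from \cite{Mehta} that it can be written as $\sum_je^{i\vartheta_j}o_jo_j^T$, where $(o_j)$ is a Haar orthogonal frame independent of the phases $\vartheta_j\in(-\pi,\pi]$. The law of the phases is rotation invariant, and the points $x_j=n\vartheta_j/2\pi$ converge in law to $\Sine$.

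Rotation invariance gives $\|(1-SU)^{-1}\|\le M^2$ with probability $1-o(1)$. Hence \eqref{eq:scatt}, section \ref{sect:glue} and Lemma \ref{lem:term} show that, in probability and in operator norm,
\[
\chi G\chi=\chi G_*\chi+\tfrac i2\Psi U(1-SU)^{-1}\Psi^T+o(\rho).
\]
Use \eqref{eq:ImG}, the identity $2e^{i\vartheta}/(1-e^{i\vartheta})=i\cot(\vartheta/2)-1$, and Proposition \ref{prop:open}. We obtain
\begin{equation}
\label{eq:G}
\rho^{-1}G=-\sum_jc_j\,e_je_j^*+o(1),\qquad c_j=\frac\pi n\cot\frac{\vartheta_j}2,\qquad
e_j=\sqrt{\frac n{4\pi\rho}}\;\Psi S^{-1/2}o_j .
\end{equation}

The functions $e_j$ are real by \eqref{eq:ImG}. We have $\langle e_j,e_l\rangle=n\,o_j^TQo_l$, where $Q$ has the same nonzero eigenvalues as $A_*/\pi\rho$. Condition on $\lambda$ and $\mathcal O_*$. By Proposition \ref{prop:open} we may assume that $\tr Q\to1$ and $\|Q\|_\HS\to0$. The variable $\langle e_j,e_l\rangle$ has mean $\delta_{jl}\tr Q$ and variance at most $C\|Q\|_\HS^2$.

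Fix $T>0$ and split the sum in \eqref{eq:G} at $|x_j|=T$. The number of terms with $|x_j|\le T$ and their coefficients are bounded in probability, and their vectors $e_j$ are asymptotically orthonormal. The nonzero eigenvalues of their sum are thus $1/x_j+o(1)$. For the other terms, marked by a prime, averaging over the frame gives
\[
\EE_o\Big\|{\sum}'c_je_je_j^*\Big\|_\HS^2={\sum_{j,l}}'c_jc_l\,\EE_o\langle e_j,e_l\rangle^2
\le C{\sum}'c_j^2+C\|Q\|_\HS^2\Big({\sum}'c_j\Big)^2 .
\]
Here we used that $\EE_o\langle e_j,e_l\rangle^2$ is the same for all $j\ne l$. The phases have constant density, so $\EE\sum'c_j^2\le C/T$. The full sum $\sum c_j$ is $\pi$ times the conjugate function of a probability measure on the circle. It is bounded in probability, by rotation invariance and the weak type inequality. The same is then true of $\sum'c_j$, for fixed $T$.

The primed part therefore tends to zero in probability, as $M\to\infty$ and then $T\to\infty$. By Weyl's inequalities, any fixed number of the largest positive and negative eigenvalues $1/\rho(\lambda_j-\lambda)$ of $\rho^{-1}G$ are approximated in probability by the corresponding numbers $-1/x_j$. Since $\Sine$ is symmetric and $|\Omega_M|\sim4\pi\rho$, we have shown that
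\begin{equation}
\label{eq:annealed}
\Xi_{\Omega_M,\lambda}\to\Sine\quad\mbox{in law, with both $\Omega_M$ and $\lambda$ random.}
\end{equation}

\subsection{Statistical stability}
The average over the boundaries can be removed.

\begin{theorem}
\label{thm:random}
For every bounded continuous $\Phi$, as $M\to\infty$,
\[
\sup_{1\le b\le K}\Big|\int_1^b\big[\Phi(\Xi_{\Omega_M,\lambda})-\EE\Phi(\Sine)\big]d\lambda\Big|\longrightarrow0\quad\mbox{in probability.}
\]
\end{theorem}

\begin{proof}
Let $\Phi_T$ be the average of $\Phi$ over the translations by $-t$, for $t\in[0,T]$. Translating $\Xi_{\Omega_M,\lambda}$ amounts to shifting $\lambda$. Replacing $\Phi$ by $\Phi_T$ thus changes the integral by $O(T/\rho)$. By \eqref{eq:annealed},
\[
\EE\int_I\big|\Phi_T(\Xi_{\Omega_M,\lambda})-\EE\Phi(\Sine)\big|\,d\lambda\longrightarrow|I|\;\EE\big|\Phi_T(\Sine)-\EE\Phi(\Sine)\big| .
\]
The process $\Sine$ is stationary and mixing, because its correlation functions are Pfaffians of a bounded kernel that vanishes at infinity \cite{Mehta}. The right hand side therefore tends to zero as $T\to\infty$.
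\end{proof}

\subsection{A fixed domain}
\label{sect:fixed}
We now return to the original units and state the main result.

\begin{theorem}
\label{thm:main}
Let $P_0$ be a rectangle, or any rectilinear domain. Let $x_0$ be a point of $\partial P_0$ that is not a corner, and let $\mathcal D$ be a disc centered at $x_0$. There exist a connected open set $\Omega$ with $P_0\subset\Omega\subset P_0\cup\mathcal D$, whose boundary is polygonal away from $x_0$, and a set $\mathcal L\subset(0,\infty)$ of upper density one, such that \eqref{eq:goal} holds as $\Lambda\to\infty$ in $\mathcal L$. In the same limit, the empirical distribution of the gaps
\[
s_j=\frac{|\Omega|}{4\pi}(\lambda_{j+1}-\lambda_j),\qquad\lambda_j\le\Lambda,
\]
converges weakly to the GOE spacing law.
\end{theorem}

\begin{proof}
Let $\Phi_1,\Phi_2,\ldots$ be continuous functions, bounded by one, that determine convergence in law. We construct increasing rectilinear domains $P_k$, and numbers $\Lambda_k\ge k^2$, such that $\Omega=P_k$ satisfies
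\begin{equation}
\label{eq:ind}
\max_{i\le l}\ \sup_{\Lambda_l/l\le\Lambda\le\Lambda_l}\big|\langle\Phi_i\rangle_{\Omega,\Lambda}-\EE\Phi_i(\Sine)\big|<\frac1l\qquad\mbox{for }l=1,\ldots,k.
\end{equation}
By dominated convergence, the left hand side is continuous under convergence of the area and of each eigenvalue.

Choose disjoint closed discs $\mathcal D_k\subset\mathcal D\setminus\{x_0\}$ shrinking to $x_0$, centered on the side of $P_0$ that contains $x_0$, and meeting $P_0$ in half discs. Suppose that $P_{k-1}$ differs from $P_0$ only in the first $k-1$ discs. Apply the construction of section \ref{sect:geom} with $P=P_{k-1}$, $K=4k^2$, and the origin at the center of $\mathcal D_k$.

The domain $R^{-1}\Omega_M$ contains $P_{k-1}$ and differs from it in a disc of radius $o(1)$. A point has zero capacity, so its eigenvalues converge to those of $P_{k-1}$ as $M\to\infty$, and so does its area. Thus \eqref{eq:ind} persists for $l<k$. Set $\Lambda_k=KR^2$. For $\Lambda\ge\Lambda_k/k$, the energies below $R^2$ contribute at most $1/(2k)$ to the left hand side of \eqref{eq:ind}. By Theorem \ref{thm:random}, for large $M$ some realization satisfies \eqref{eq:ind} also for $l=k$.

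This realization is an increasing union of rectilinear domains containing $P_{k-1}$. Dirichlet eigenvalues and areas converge along increasing unions, so one of these domains can serve as $P_k$. For the same reason, $\Omega=\bigcup_kP_k$ satisfies \eqref{eq:ind} for all $l$, with $\le$ in place of $<$. We take $\mathcal L=\bigcup_l[\Lambda_l/l,\Lambda_l]$.

Let $\mu_\Lambda$ be the empirical distribution of the gaps. By Weyl's law, the fraction of $\lambda\le\Lambda$ for which $\Xi_{\Omega,\lambda}$ has no point in $[0,t]$ is $\int(s-t)_+\,d\mu_\Lambda(s)+o(1)$. Along $\mathcal L$, it converges to the probability $E_1(t)$ of the same event for $\Sine$. These functions of $t$ are convex, so their derivatives converge. Hence $\mu_\Lambda(t,\infty)\to-E_1'(t)$, which is the tail of the GOE spacing law.
\end{proof}

\section{Summary}
\label{sect:summary}
We have constructed a bounded planar domain with GOE eigenvalue statistics along a set of cutoffs of upper density one. The argument has three steps. First, straightening a weak random boundary shows that a guide of polynomial length mixes all but a small fraction of its modes by a Haar matrix. Second, a tree of such guides reduces a macroscopic opening to a single thin lead, while preserving the power radiated by each fixed source. Third, closing this lead transfers the statistics of the circular ensemble to the cavity.

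The restriction on the cutoffs has a specific cause. We control a funnel in its own band of energies, and again at much higher energies, where its rectilinear approximation is just part of a polygon. We have no estimate in between. Whether \eqref{eq:goal} holds for some domain through all values of $\Lambda$, and whether the domain can be simply connected or smooth, remain open.

\appendix
\section{Proof of Lemma \ref{lem:taper}}
\label{ap:taper}
Let the widths be $w$ and $w'$, and put $\sigma=M^{-20}$. Let $\varrho$ be monotone and smooth with bounded derivatives, equal to $1$ on $(-\infty,0]$ and to $w'/w$ on $[1,\infty)$. The taper is the image of $\RR\times(0,w)$ under
\[
(z,y)\mapsto\Big(\int_0^z\varrho(\sigma s)\,ds-\tfrac12\sigma\varrho'(\sigma z)y^2,\ \varrho(\sigma z)y\Big).
\]
The columns of the Jacobian matrix are $(\varrho-\frac12\sigma^2\varrho''y^2,\sigma\varrho'y)$ and $(-\sigma\varrho'y,\varrho)$. The map is thus conformal up to $O(\sigma^2M^2)$. In the straight guide, the quadratic form of the equation is $\int(|\nabla u|^2-\lambda\varrho^2|u|^2)$, plus a form with coefficients $O(\sigma^2M^2)$ supported in $0\le z\le1/\sigma$.

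Let $S^0$ and $\psi_j^0$ be the scattering matrix and states without this last form. Green's formula gives
\[
|S_{jl}-S^0_{jl}|\le C\sigma^2M^2\|\psi^0_j\|_{H^1}\|\psi_l\|_{H^1},
\]
with norms taken over $0\le z\le1/\sigma$. Lemma \ref{lem:spec}(i) applies to $-\varrho^{-2}\Delta$ with the same proof. Hence $\int_I\|S-S^0\|_\HS\,d\lambda\le C\sigma M^3$, and $\|S-S^0\|\le M^{-10}$ outside a set of measure $O(M^{-7})$.

The equation for $S^0$ separates into the equations $v''+k_j^2v=0$, where $k_j^2=\lambda\varrho(\sigma z)^2-(\pi j/w)^2$. A mode that is evanescent at the narrow end is totally reflected. For a mode that propagates there, \eqref{eq:thr} gives $k_j^2\ge cM^{-3/2}$ everywhere. The Liouville--Green transformation then bounds its reflection coefficient by $C\int|k_j^{-1/2}(k_j^{-1/2})''|\,dz\le C\sigma M^4$.

\section{Proof of Lemma \ref{lem:junc}}
\label{ap:junc}
For a solution $u$, the tensor
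\[
\Sigma_{ab}=2\operatorname{Re}(\partial_au\,\partial_b\overline u)-\delta_{ab}(|\nabla u|^2-\lambda|u|^2)
\]
has zero divergence. On a smooth Dirichlet wall, it maps the normal to a multiple of the normal. In a lead, the integral of $\Sigma_{zz}$ over the cross-section is $2\sum_j\beta_j(|a_j|^2+|b_j|^2)$, since the decaying modes contribute zero.

Let $\mathbf e$ be a Lipschitz vector field that is tangent to the walls, vanishes near corners and ends of walls, and equals the unit axial vector far in the leads. For the bend, take the unit tangent to the curves parallel to the center line. For the merge and the comb, take the axial vector, cut off at unit distance from the ends of the dividing walls. The sum of $\sup_\square|\nabla\mathbf e|$ over a grid of unit squares is respectively $O(\theta M)$, $O(1)$ and $O(\delta MB)$. In each case it is $o(n)$.

Integrate $\operatorname{div}(\Sigma\mathbf e)=\Sigma:\nabla\mathbf e$, and sum over the states incident from one side. Let $\beta$ and $\beta'$ be the diagonal matrices of wavenumbers on this side and the other. We get
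\[
\tr\beta+\tr(r^*\beta r)=\tr(t^*\beta't)+\mathcal E\le\tr\beta'+\mathcal E,
\]
where $\int_I|\mathcal E|\,d\lambda=o(n)$ by Lemma \ref{lem:spec}(i). Each lead of width $w$ has $\sum_j\beta_j=\lambda w/4+O(1)$. The total widths on the two sides differ by $o(n)$, and there are $o(n)$ leads. Therefore $\tr(r^*\beta r)=o(n)$ for most $\lambda$. At most $C\tau^2n+o(n)$ modes have $\beta_j<\tau$, so $\|r\|_\HS^2\le C\tau^2n+o(n)/\tau$. Let $\tau\to0$ slowly.

\section{Proof of Lemma \ref{lem:poly}}
\label{ap:poly}
We use semiclassical measures \cite[Chapter 5]{Zw}, and avoid the corners as in \cite{ZZ}. Divide all lengths by $R$. The wavenumber becomes $k=R\sqrt\lambda$, and the normalization in \eqref{eq:modes} is unchanged. If the lemma fails, there is a sequence with $k\to\infty$, $N=n(WR)-o(k)$ and
\[
\sum_j\|u_j\|^2_{L^2(P')}\le(1-\eta)|P| .
\]
Along a subsequence, $\sum_j\langle u_j,\operatorname{Op}_{1/k}(f)u_j\rangle\to\int f\,d\mu$ for all $f\in C_c^\infty(T^*P')$. The measure $\mu$ is positive, has mass at most $(1-\eta)|P|$, is carried by unit covectors, and is locally invariant under free motion. The odd extension of a solution across a side is again a solution. Thus $\mu$ is also invariant under transversal reflections away from the corners.

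We compute $\mu$ in the corridor, on the directions pointing towards $P$. After odd periodic extension in $y$, a symbol compactly supported near these directions sees only the plane waves in \eqref{eq:modes} that travel towards $P$ and have $\beta_l\ge ck$. The sum of the outer products of their amplitude vectors is a projection of corank $o(k)$. Each of these waves has squared norm $O(1/k)$, so replacing the projection by the identity makes an error $o(1)$. The sum over the modes is then a Riemann sum, and it shows that $\mu=dx\,d\omega/2\pi$ on these directions, where $\omega$ is the angle of the ray.

The polygon $P$ is connected and rational. By \cite{ZK}, for all but countably many directions, every billiard half orbit that avoids the corners is dense in its invariant surface. Hence almost every ray in $P$, followed backwards, reaches the opening transversally in finite time without meeting a corner. A neighborhood of that ray is the image, under the billiard flow, of an open set of incoming rays in the corridor. Thus $\mu=dx\,d\omega/2\pi$ on an open subset of full measure of the unit cotangent bundle of $P$. Its mass is then at least $|P|$, a contradiction.

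\end{document}
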